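\documentclass[reqno,10pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{parskip}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\def\R{\mathbb{R}}
\def\C{\mathbb{C}}
\def\bH{\mathbb{H}}
\def\e{\varepsilon}
\def\sd{\mathsf{d}}
\def\cL{\mathcal{L}}
\def\cV{\mathcal{V}}
\def\cF{\mathcal{F}}
\def\cB{\mathcal{B}}
\def\cU{\mathcal{U}}
\def\cG{\mathcal{G}}
\def\re{\operatorname{Re}}

\begin{document}

\title[Non-uniqueness for the thin film equation]{Non-uniqueness of zero contact angle solutions to the thin film equation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
In this article, we show that the zero contact angle condition does not single out a solution of the thin film equation $h_t+(h^nh_{xxx})_x=0$. For every $1/2<n<(9-3\sqrt3)/4\approx0.95$, we exhibit compactly supported $C^3$ initial data with infinitely many solutions. All of them have bounded curvature, zero contact angle and a $C^1$ free boundary, and they satisfy the energy and entropy balances with equality. This gives a negative answer to a question of Beretta, Bertsch and Dal Passo. For $1/2<n<3/4$, we also show that the initial datum does not decide whether the free boundary waits.
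\end{abstract}
\maketitle

\section{\bf Introduction}

This article concerns the uniqueness of non-negative solutions to the thin film equation
\begin{equation}\label{TFE}
\left\{\begin{aligned}
\partial_t h+\partial_x(h^n\partial_x^3h)&=0;\\
h(0)&=h_0.
\end{aligned}\right.
\end{equation}
Weak solutions were first constructed by F.~Bernis and A.~Friedman \cite{BF}. They are not unique, because the weak formulation leaves the slope at the edge of the support free. For $0<n<3$, E.~Beretta, M.~Bertsch and R.~Dal Passo \cite{BBD}, and A.L.~Bertozzi and M.~Pugh \cite{BP}, obtained weak solutions which obey a family of entropy inequalities and are therefore $C^1$ in space for almost every time. These are the {\em strong}, or {\em zero contact angle}, solutions. The theory of finite speed of propagation and of waiting times has been developed for them, see \cite{Ber,DGG,DF}. In \cite[p.~178]{BBD}, it was asked whether the zero contact angle condition makes the solution unique.

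The known partial answers are affirmative. Uniqueness holds in suitable function spaces near special solutions \cite{GKO,GGKO,John,GW}, and for a Dirac mass when $n=1$ \cite{MMT}. By means of maximal regularity on singular manifolds, Y.~Shao \cite[Section~4.4]{Shao} treated all $n>0$ and data comparable to $\sd^\alpha$ with $\alpha\geq4/n$, where $\sd$ is the distance to the edge of the support. His local solution is unique in a weighted H\"older class, and its support does not move. Recently, R.~Taranets and M.~Chugunova \cite{TC} proved uniqueness under additional conditions on $hh_{xx}/h_x^2$ near the free boundary. They record that the question of \cite{BBD} is still open. In the known examples of non-uniqueness, such as those in \cite{BBD,CKV}, one of the competing solutions violates the zero contact angle condition.

We will show that the answer is negative, even for solutions much better than strong ones. A continuous function $h\geq0$ on $\R\times[0,T]$ is called a {\em regular solution} if it has the following properties.
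\begin{itemize}
\item[(R1)] $\{h(\cdot,t)>0\}=(x_-(t),x_+(t))$ with $x_\pm\in C^1([0,T])$. On the set $\{h>0,\,t>0\}$, $h$ is a smooth solution of the thin film equation.
\item[(R2)] On this set, $h\leq C\sd_t^2$ and $\sd_t|h_x|+\sd_t^2|h_{xx}|\leq Ch$, where $\sd_t$ is the distance to $\{x_\pm(t)\}$.
\item[(R3)] The velocity $V:=h^{n-1}h_{xxx}$ is bounded and tends to $x_\pm'(t)$ as $x\to x_\pm(t)$. Moreover, $V_x$ is bounded when $t$ stays away from $0$.
\end{itemize}
Such a function is bounded in $C^{1,1}(\R)$, so its contact angle vanishes at every time. It is a weak solution, and it satisfies the energy inequality and the local entropy inequalities with equality. See Proposition~\ref{identities}.

We call $h_0$ an {\em $\alpha$-droplet} if it vanishes outside $\Omega:=(0,1)$, is smooth and positive in $\Omega$, and equals $\sd^\alpha$ in $\Omega$ near $\partial\Omega$, where $\sd:=\operatorname{dist}(\cdot,\partial\Omega)$. Two solutions are called {\em distinct} if they do not agree on any time interval $[0,T]$ with $T>0$.

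\begin{theorem}\label{main}
Let $\frac12<n<n_*:=\frac{9-3\sqrt3}{4}$, and let $h_0$ be an $\alpha$-droplet.
\begin{itemize}
\item[(a)] If $\alpha=3/n$, then \eqref{TFE} has infinitely many distinct local regular solutions. The support of each of them shrinks instantaneously.
\item[(b)] For every $J\in\mathbb N$ there is some $\alpha_J>3/n$ such that, if $3/n\leq\alpha<\alpha_J$, then \eqref{TFE} has at least $J$ such solutions.
\item[(c)] If $n<3/4$ and $\alpha>3/n$ is sufficiently close to $3/n$, then \eqref{TFE} has in addition a local regular solution with constant support. For each $t>0$, this solution is comparable to $\sd^{4/n}$ in $\Omega$.
\end{itemize}
\end{theorem}

These initial data belong to $C^3(\R)$, and the solutions extend to global strong solutions, see Corollary~\ref{global}. By (b) and (c), for an interval of exponents $\alpha$, the free boundary issuing from one datum may either retreat at once or wait. The theorem makes no assertion for other values of $n$, in particular not for $n=1,2$.

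The proof starts from the receding traveling wave $(x-ct)_+^{3/n}$. We rewrite the equation for self-similar solutions as a quadratic system in $\R^4$, in which this wave is a heteroclinic orbit. For $n<n_*$, the orbit emanates from a saddle-focus. The profiles with a quadratic zero at the edge spiral around it, and so they meet the condition at infinity infinitely often. The waiting solution comes from a heteroclinic cycle through the same saddle-focus. We then attach each profile to a droplet of finite mass by a maximal regularity argument in weighted spaces.

Several of the ingredients have a history. Traveling waves of \eqref{TFE} were analyzed in \cite{BKO}. J.F.~Blowey, J.R.~King and S.~Langdon \cite{BKL} used self-similar solutions in a formal and numerical study of power-law data, and predicted both retreat and waiting below the exponent $4/n$. A different four-dimensional system appears in \cite{CKV}. The analysis of orbits passing a saddle-focus goes back to L.P.~Shilnikov \cite{Shil}. Oscillation around a singular solution is known to produce multiple expanders for the harmonic map flow \cite{GR,GGM}, and self-similar non-uniqueness has been localized for other equations in \cite{JS,GGM}. Coercivity in power-weighted spaces at a contact line is used in \cite{GKO,GGKO}.

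The paper has four further sections. Section~2 introduces the profiles and the quadratic system. In Section~3, we construct the profiles. Section~4 contains the linear theory, and in Section~5 we apply it to prove Theorem~\ref{main}.

{\bf Assumptions on the exponents:} We always assume $1/2<n<n_*$ and $3/n\leq\alpha<4/n$, and put
$$\nu:=3/n,\qquad K:=\nu(\nu-1)(\nu-2),\qquad\gamma:=3\nu/2-2.$$
The condition on $n$ means $2+2/\sqrt3<\nu<6$. Hence the equation
\begin{equation}\label{sigma}
\sigma^2+(3\nu-4)\sigma+3(\nu-1)(\nu-2)=0,
\end{equation}
whose discriminant is $-3\nu^2+12\nu-8$, has a root $\sigma=-\gamma+i\omega$ with $\omega>0$. Moreover,
\begin{equation}\label{gap}
\gamma<\nu+1,\qquad\text{and}\qquad\nu<\gamma\ \text{ iff }\ n<3/4.
\end{equation}

{\bf Notations:} We write $f\sim g$ if $f/g$ lies between two positive constants. For a variable $y$, we put $D_y:=y\partial_y$. A quantity depending on small $t>0$ is called {\em tame} if it is bounded by $Ct^{-C}$ for some $C$.

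\section{\bf Preliminaries}

\subsection{\bf Regular solutions}

\begin{prop}\label{identities}
Let $h$ be a regular solution. Let $-1/2<r\leq1$, $\cG''(h)=h^{r-n}$ and $\cG(0)=0$. With all expressions extended by zero to $\{h=0\}$, the identities
\begin{align*}
\partial_th+\partial_x(hV)&=0,\\
\partial_t\tfrac12h_x^2+\partial_x\big(h_x(hV)_x-h_{xx}hV\big)&=-h^nh_{xxx}^2,\\
\partial_t\cG(h)+\partial_x\big(\cG'(h)hV-h^rh_xh_{xx}+\tfrac r3h^{r-1}h_x^3\big)&=-h^rh_{xx}^2-\tfrac{r(1-r)}3h^{r-2}h_x^4
\end{align*}
hold in $\mathcal D'(\R\times(0,T))$. The right-hand sides are integrable, and $h$, $h_x^2$ and $\cG(h)$ are continuous up to $t=0$.
\end{prop}
\begin{proof}
Where $h>0$, the identities follow by differentiation. By (R2) and (R3), the second right-hand side is bounded and the third is $O(\sd_t^{2r})$. All densities and fluxes tend to zero as $\sd_t\to0$, locally uniformly in $t>0$. For instance, $h^rh_xh_{xx}$ and $h^{r-1}h_x^3$ are $O(\sd_t^{2r+1})$. We may thus integrate against a test function over $\{h>0,\,\sd_t>\delta\}$ and let $\delta\to0$. Lastly, $h_x$ is continuous, since $h$ is continuous and bounded in $C^{1,1}(\R)$.
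\end{proof}

\subsection{\bf Self-similar profiles}
Put $R=R(t):=(K(4-n\alpha)t)^{1/(4-n\alpha)}$. The function $R^\alpha H(x/R)$ solves the thin film equation iff
\begin{equation}\label{profile}
(H^nH''')'=K(\xi H'-\alpha H).
\end{equation}
This equation is invariant under
\begin{equation}\label{scaling}
H\mapsto\lambda^{4/n}H(\cdot/\lambda),\qquad\lambda>0.
\end{equation}
Let $H$ be a positive solution on $(\xi_0,\infty)$, and put $y:=\xi-\xi_0$. Suppose that $H/\xi^\alpha\to1$ as $\xi\to\infty$, and that $D_y^j\log H$ is bounded for each $j\geq1$. We call $H$
\begin{itemize}
\item a {\em receding profile} if $\xi_0>0$ and, for some $\kappa>0$ and all $j\geq0$, $D_y^j(y^{-2}H-\kappa)=O(y^{3-2n})$ as $y\to0$;
\item a {\em waiting profile} if $\xi_0=0$ and $H\sim y^{4/n}$ on $(0,1]$.
\end{itemize}
Since $\alpha\neq4/n$, any positive limit of $H/\xi^\alpha$ can be normalized to $1$ by \eqref{scaling}.

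\subsection{\bf A quadratic system}
Given a positive solution of \eqref{profile} with $\xi>0$, we set
$$\ell:=\Big(\frac{H^n}{\xi}\Big)^{1/3},\quad a:=\frac{\ell H'}{H},\quad b:=\frac{\ell^2H''}{H},\quad c:=\frac{\ell^3H'''}{KH},\quad\e:=\frac\ell\xi.$$
Let a dot stand for $d/ds:=\ell\,d/d\xi$. Then $g:=\dot\ell/\ell=a/\nu-\e/3$, and \eqref{profile} becomes
\begin{equation}\label{system}
\left\{\begin{aligned}
\dot a&=b-a^2+ga,&\dot b&=Kc-ab+2gb,\\
\dot c&=a(1-c)-\e(\alpha+c),\qquad&\dot\e&=\e(g-\e).
\end{aligned}\right.
\end{equation}
Conversely, an orbit in $\{\e>0\}$ gives a positive solution of \eqref{profile}, unique up to \eqref{scaling}, through
\begin{equation}\label{reconstruct}
\dot\xi=\e\xi,\qquad H^n=\e^3\xi^4,\qquad\dot H=aH.
\end{equation}
The invariant hyperplane $\{\e=0\}$ contains the equilibria
$$O:=(0,0,0,0),\qquad P:=(\nu,\nu(\nu-1),1,0).$$
For $\alpha=\nu$, the traveling wave $(x-Kt)^\nu$ corresponds to $H=(\xi-1)^\nu$. Its orbit
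$$\Gamma:\quad(a,b,c,\e)=\big(\nu\xi^{-1/3},\ \nu(\nu-1)\xi^{-2/3},\ \xi^{-1},\ (\xi-1)\xi^{-4/3}\big),\qquad\xi>1,$$
runs from $P$ to $O$, and $s\sim\xi^{1/3}$ for large $\xi$.

The Jacobian at $P$ is block triangular. Its $(a,b)$-block is
$$\begin{pmatrix}-2(\nu-1)&1\\-(\nu-1)(\nu-2)&-(\nu-2)\end{pmatrix},$$
with characteristic equation \eqref{sigma}. Hence the eigenvalues at $P$ are $\sigma,\bar\sigma,-\nu,1$.

We also use a {\em second chart} $(a,b,\tilde c,\e)$, defined by $c=1-\e\tilde c$. In this chart, the third equation of \eqref{system} reads
\begin{equation}\label{chart2}
\dot{\tilde c}=\alpha+1-(a+g)\tilde c.
\end{equation}
The system again extends to $\e=0$. The role of $P$ is taken by the equilibrium $\tilde P$ with $\tilde c=(\alpha+1)/(\nu+1)$, whose eigenvalues are $\sigma,\bar\sigma,-\nu-1,1$. In $\{\e>0\}$, $P$ and $\tilde P$ have the same unstable orbit. Note that
\begin{equation}\label{mass}
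\tilde c=\frac{(\alpha+1)M}{\ell H},\qquad\text{where}\quad M:=\frac{\xi H-H^nH'''/K}{\alpha+1},\quad M'=H.
\end{equation}

\begin{prop}\label{inner}
An orbit of \eqref{system} through a point with $\e=0$, $a,b>0$ and $0<c\leq1$ converges to $P$ as $s\to\infty$.
\end{prop}
\begin{proof}
These inequalities are preserved, and $c$ is non-decreasing. Put $d\tau=a\,ds$, $U:=(a/\nu)^2$ and $\beta:=2-2/\nu>1$. Then $(\partial_\tau+\beta)U=2b/\nu^2$, $c_\tau=1-c$, and
\begin{equation}\label{Ueq}
(\partial_\tau+\beta-1)(\partial_\tau+\beta)U=\beta(\beta-1)\,c\,U^{-1/2}.
\end{equation}
Consequently,
$$\partial_\tau\Big[\tfrac12U_\tau^2+\beta(\beta-1)\big(\tfrac12U^2-2cU^{1/2}\big)\Big]\leq-(2\beta-1)U_\tau^2.$$
So $U$ and $U_\tau$ are bounded, and $U_\tau\in L_2$. The right-hand side of \eqref{Ueq} now has a positive lower bound. Integrating the two first order factors gives $\inf U>0$. Thus the orbit is global, $\tau\to\infty$ and $c\to1$. Since $U_{\tau\tau}$ and $U_{\tau\tau\tau}$ are bounded, $U_\tau$ and $U_{\tau\tau}$ tend to zero. Then \eqref{Ueq} yields $U\to1$, and hence $b\to\nu(\nu-1)$.
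\end{proof}

\begin{prop}\label{outer}
There are a point $Q\in\Gamma$ and a $C^3$ function $(p,\alpha)\mapsto\Phi_\alpha(p)$ with $\Phi_\nu(Q)=0$ such that the following holds for $(p,\alpha)$ near $(Q,\nu)$.
\begin{itemize}
\item[(a)] If $\Phi_\alpha(p)=0$, then the solution $H$ determined by $p$ exists for all large $\xi$, and $H/\xi^\alpha$ has a finite positive limit. For each $j\geq1$, $D_\xi^j\log H$ is bounded as $\xi\to\infty$.
\item[(b)] If $\Phi_\alpha(p)>0$, then the forward orbit of $p$ contains a point $\mathsf E_\alpha(p)$ with
$$\e(\mathsf E_\alpha(p))\sim1/|\log\Phi_\alpha(p)|.$$
This point and the time needed to reach it are continuous in $(p,\alpha)$. The map $\mathsf E$ extends continuously to $\{\Phi=0\}$, where its value is a point $L_\alpha$ with $\e=0$, $a,b>0$ and $0<c<1$.
\end{itemize}
\end{prop}
\begin{proof}
(i) We append the equation $\dot\alpha=0$ and linearize at $(O,\nu)$. With $w:=(a-\nu\e,b,c)$, this gives $\dot w=(w_2,Kw_3,w_1)$ and $\dot\e=\dot\alpha=0$. The eigenvalues in the $w$-space are the cube roots of $K$. Let $w_u$ be the coordinate along the eigenvector $(1,\lambda_0,1/\lambda_0)$ of $\lambda_0:=K^{1/3}$, and let $w_s\in\C$ be the coordinate belonging to $\lambda_0e^{2\pi i/3}$.

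By the center-stable manifold theorem \cite{Kel}, there is a locally invariant $C^3$ graph $w_u=\psi(w_s,\e,\alpha)$, tangent to $\{w_u=0\}$ and containing the equilibria $(O,\alpha)$. Put $\Phi:=w_u-\psi$ and $\Lambda:=\e(1-c)^{1/\nu}$. By \eqref{system},
$$\frac{\dot\Lambda}{\Lambda}=\e\Big(\frac{\alpha+c}{\nu(1-c)}-\frac43\Big).$$
Let $r>0$ be small and $|\alpha-\nu|\leq r$. In $\cB:=\{|\Phi|\leq r,\,|w_s|\leq r,\,0\leq\e\leq r\}$, we have
\begin{gather*}
\dot\Phi=(\lambda_0+O(r))\Phi,\qquad\dot\Lambda=-(\tfrac13+O(r))\Lambda^2,\\
\tfrac{d}{ds}|w_s|\leq-\tfrac{\lambda_0}2|w_s|+O(r)(|w_s|+|\Phi|+\e).
\end{gather*}
So an orbit starting in $\cB$ with $0<\e<r/2$ can leave only through $|\Phi|=r$, and until then $\e\sim(\e(0)^{-1}+s)^{-1}$. We choose $Q\in\Gamma$ with $\e(Q)<r/2$ such that its forward orbit lies in the interior of $\cB$. This forces $\Phi_\nu(Q)=0$.

(ii) If $\Phi_\alpha(p)=0$, the orbit stays in $\cB$ and tends to $O$, with $\e\sim1/s$. In particular, $\xi\to\infty$. For fixed $\alpha$ and any $N$, there is a $C^N$ center manifold
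$$(a,b,c)=\psi_N(\e)=(\alpha\e,0,0)+O(\e^2).$$
The deviation $\varrho:=(a,b,c)-\psi_N(\e)$ solves $\dot\varrho=\mathcal M(\varrho,\e)\varrho$, where $\mathcal M\in C^{N-2}$ and $\mathcal M(0,0)$ is hyperbolic. Being bounded, $\varrho$ decays exponentially. Hence $\frac d{ds}\log(H/\xi^\alpha)=a-\alpha\e$ is integrable.

Next, $D_\xi=\e^{-1}d/ds$. Both $D_\xi\log H=a/\e$ and $D_\xi\e=a/\nu-4\e/3$ are $C^{N-1}$ functions of $\e$, up to terms containing a factor $\varrho$. Such terms stay exponentially small under $D_\xi$. Since $N$ is arbitrary, (a) follows.

(iii) If $\Phi_\alpha(p)>0$, the orbit crosses $\{\Phi=r\}$ transversally after a time $\sim|\log\Phi_\alpha(p)|$. Let $\mathsf E_\alpha(p)$ be the crossing point. As $\Phi_\alpha(p)\to0$, any limit of these points has its entire backward orbit in $\cB\cap\{\e=0\}$. Within $\{\e=0\}$, $O$ is hyperbolic. So the limit is the unique point $L_\alpha$ of the local unstable curve of $O$ with $\Phi=r$. This curve is tangent to $(1,\lambda_0,1/\lambda_0)$, which gives the asserted signs.
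\end{proof}

\section{\bf Construction of profiles}

\subsection{\bf Linearization at the traveling wave}
In this and the next subsection, $y=\xi-1$, and a hat denotes a first variation. Linearizing \eqref{profile} at $(H,\alpha)=(y^\nu,\nu)$, we obtain for $u=\hat H$
\begin{equation}\label{lin}
(y^3u''')'+(n-1)Ku'=K(yu'-\nu u-\hat\alpha y^\nu).
\end{equation}
A solution $(u,\hat\alpha)$ induces a variation of $\Phi_\alpha$ at $Q$, which we denote by $\cL(u,\hat\alpha)$. We extend $\cL$ to complex solutions by linearity.

\begin{prop}\label{linear}
Equation \eqref{lin} has solutions with the following behavior as $y\to0$:
\begin{itemize}
\item[(a)] $u^\sigma=y^{\nu+\sigma}(1+O(y))$, with $\hat\alpha=0$ and $\cL(u^\sigma,0)\neq0$;
\item[(b)] if $\nu>4$, $u^0=1+O(y)$, with $\hat\alpha=0$ and $\cL(u^0,0)>0$;
\item[(c)] $u^*=O(y^{\nu+1})$, with $\hat\alpha=1$ and $\cL(u^*,1)<0$.
\end{itemize}
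The remainder estimates are preserved by $D_y$.
\end{prop}
\begin{proof}
(i) We first relate $\cL$ to the growth of real solutions. In the coordinates $(\Phi,w_s,\e,\alpha)$, the variational system along $\Gamma$ has the matrix
$$\operatorname{diag}(\lambda_0,\lambda_0e^{2\pi i/3},0,0)+O(1/s),$$
and the equation for $\hat\Phi$ is decoupled. If $\cL=0$, then $\hat\Phi\equiv0$, and by Gronwall's inequality the other components grow at most polynomially in $s$. If $\cL>0$, then $\hat\Phi=e^{(\lambda_0+o(1))s}$ and the other components are $o(\hat\Phi)$. In that case $\hat a=(1+o(1))\hat\Phi$.

These variations are taken at fixed $s$. By \eqref{reconstruct}, the variation of $H$ at fixed $\xi$ satisfies
$$\frac uH=\text{const}+\int\hat a\,ds-\frac a\e\int\hat\e\,ds,$$
and $a/\e$ is bounded for large $s$. Therefore $u$ is polynomially bounded as $y\to\infty$ if $\cL=0$, and $u\to\pm\infty$ faster than every power of $y$ if $\pm\cL>0$.

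(ii) The left-hand side of \eqref{lin} maps $y^\mu$ to $\mathsf p(\mu)y^{\mu-1}$, where
\begin{align*}
\mathsf p(\mu)&=\mu\big[\mu(\mu-1)(\mu-2)+(n-1)K\big]\\
&=\mu(\mu-\nu+1)(\mu-\nu-\sigma)(\mu-\nu-\bar\sigma).
\end{align*}
Thus $y^\mu\sum_{j\geq0}u_jy^j$ solves the homogeneous equation if $\mathsf p(\mu)=0$ and
\begin{equation}\label{recursion}
u_{j+1}=\frac{K(\mu+j-\nu)}{\mathsf p(\mu+j+1)}\,u_j.
\end{equation}
Take $\mu=\nu+\sigma$ and $u_0=1$. No numerator or denominator vanishes, and $|u_{j+1}/u_j|\sim j^{-3}$ for large $j$. So $\sum u_jy^j$ is an entire function of order $1/3$ and is not a polynomial. By the Phragm\'en--Lindel\"of theorem, an entire function of order less than $1/2$ which is bounded on a ray is constant. Subtracting a Taylor polynomial and dividing by a power of $y$, we infer that our series is not polynomially bounded on $(0,\infty)$. Now (i) gives (a).

(iii) For $\mu=0$, $u_0=1$ and $\nu\in(4,6)\setminus\{5\}$, \eqref{recursion} yields
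$$u_j=\frac{\nu(\nu-1)}{(j-\nu)(j+1-\nu)}\cdot\frac{K^j}{j!\prod_{i=1}^j|i-\nu-\sigma|^2}.$$
These numbers are positive for $j\geq6$, which proves (b). To treat $\nu=5$, we subtract $u_4$ times the exact solution $y^{\nu-1}-y^\nu/3$ and let $\nu\to5$. Since $u_5/u_4=-1/3+O(\nu-5)$, the poles cancel. The limit contains multiples of $y^4\log y$ and $y^5\log y$, while the terms with $j\geq6$ keep their form.

(iv) For (c), take $u^*=\sum_{j\geq1}u_jy^{\nu+j}$, where $u_1=-K/\mathsf p(\nu+1)$ and \eqref{recursion} holds with $\mu=\nu$ for $j\geq1$. All coefficients are negative.
\end{proof}

\subsection{\bf Passing the saddle-focus}
Fix a small $\e_2>0$. The unstable orbit of $P$ crosses $\{\e=\e_2\}$ near $P$. Let $s_2$ be the time from this crossing to $Q$ when $\alpha=\nu$. For $\alpha$ near $\nu$, let $Q_\alpha$ be the point reached after the same time.

We consider a point $p_*$ with $\e(p_*)=0$ in one of two cases.
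\begin{itemize}
\item[(A)] We use the second chart. The orbit of $p_*$ converges to $\tilde P$, and $(a,b)(p_*)\neq(\nu,\nu(\nu-1))$.
\item[(B)] We use the first chart, and $n<3/4$. The orbit of $p_*$ converges to $P$, and $c(p_*)<1$.
\end{itemize}
For $p$ near $p_*$ with $\e(p)>0$, we follow the orbit of $p$ to $\{\e=\e_2\}$, and then for the further time $s_2$. We call the end point $\mathsf T_\alpha(p)$, and put $\varphi_\alpha:=\Phi_\alpha\circ\mathsf T_\alpha$.

\begin{prop}\label{passage}
The map $(p,\alpha)\mapsto\mathsf T_\alpha(p)$ is well defined near $(p_*,\nu)$, and it extends continuously to $\{\e=0\}$ with the value $Q_\alpha$. If $\alpha>\nu$ is close to $\nu$, then $\Phi_\alpha(Q_\alpha)<0$. As $p\to p_*$,
\begin{align}
\varphi_\nu(p)&=\re\big(C_*\e(p)^{-\sigma}\big)+o(\e(p)^\gamma),&&C_*\in\C\setminus\{0\},&&\text{in case {\rm(A)}},\label{spiral}\\
\varphi_\nu(p)&=(C_*+o(1))\,\e(p)^\nu,&&C_*>0,&&\text{in case {\rm(B)}}.\label{film}
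\end{align}
\end{prop}
\begin{proof}
(i) Following the flow for a fixed time preserves the hypotheses, and multiplies $\e(p)$ by a continuous positive factor. So we may assume that $p_*$ is close to the equilibrium. There we divide the vector field by $g-\e$, which is close to $1$. In the new time $\tau$, we have $\e=\e(p)e^\tau$. The unstable manifold is a smooth graph over the $\e$-axis. The deviation $v\in\R^3$ of the first three coordinates from this graph satisfies
$$v_\tau=B(\e)v+O(|v|^2).$$
Put $\lambda:=\sigma$ in case (A), $\lambda:=-\nu$ in case (B), and $\gamma_0:=-\re\lambda$. The eigenvalues of $B(0)$ are distinct. By \eqref{gap}, those other than $\lambda,\bar\lambda$ have real part less than $-\gamma_0$. Thus, in a suitable norm,
$$|v|_\tau\leq(-\gamma_0+C\e+C|v|)|v|.$$
As long as $\e\leq\e_2$, this gives first $|v|\leq|v(0)|e^{-\gamma_0\tau/2}$, and then
\begin{equation}\label{vdecay}
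|v|\leq Ce^{-\gamma_0\tau}=C(\e(p)/\e)^{\gamma_0}.
\end{equation}
The estimate is uniform for $\alpha$ near $\nu$, and the first assertion follows.

(ii) Let $\alpha=\nu$. The linear equation
\begin{equation}\label{fuchs}
\e\,dv/d\e=B(\e)v
\end{equation}
has a basis of solutions $\e^{\lambda'}(v_{\lambda'}+o(1))$, $\e\to0$, where $(\lambda',v_{\lambda'})$ runs through the eigenpairs of $B(0)$. Let $\Psi$ be the solution belonging to $\lambda$. The real solutions of size $O(\e^{-\gamma_0})$ are precisely the real parts of the multiples of $\Psi$. Solutions of \eqref{fuchs} are the variations of $\Gamma$ modulo the direction of the flow. Since $d\Phi$ annihilates this direction, $\cL$ acts on them.

Note that $\e=y(1+O(y))$ on $\Gamma$. In case (A), $u^\sigma$ induces variations of $a$, $b$ and $\e$ of size $O(y^{-\gamma})$. The same is true for $\tilde c$. Indeed, the variation of $M$ in \eqref{mass} is $y^{\nu+\sigma}$ times a power series and has derivative $u^\sigma$, so it is $O(y^{\nu+1-\gamma})$. Hence $\cL(\Psi)\neq0$ by Proposition~\ref{linear}(a).

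In case (B), $u^0$ induces a variation of size $O(y^{-\nu})$. Since $c=H^{n-1}H'''/(K\xi)$, we have $-\hat c=(1-n+o(1))y^{-\nu}$. We normalize the third component of $v_\lambda$ to be $-1$. Then $\cL(\Psi)>0$ by Proposition~\ref{linear}(b).

Finally, \eqref{fuchs} has no non-trivial bounded solution. So the $\alpha$-derivative of the unstable graph is the only bounded solution of the inhomogeneous variational equation. In the first chart, $u^*$ induces such a solution. Therefore $\frac d{d\alpha}\Phi_\alpha(Q_\alpha)=\cL(u^*,1)<0$ at $\alpha=\nu$.

(iii) Let $\Pi$ be the functional with $\Pi B(0)=\lambda\Pi$ and $\Pi v_\lambda=1$. Put $\zeta:=e^{-\lambda\tau}\Pi v$. By \eqref{vdecay},
\begin{equation}\label{zeta}
|\zeta_\tau|\leq C(\e+e^{-\gamma_0\tau}).
\end{equation}
Consider first the orbit of $p_*$. In case (A), the equations for $(a,b)$ are closed on $\{\e=0\}$, and $|\Pi v|\sim|(v_1,v_2)|$. In case (B), $\Pi v=1-c$ and $(1-c)_\tau=-\nu(1-c)$. In both cases $\zeta(0)\neq0$ and $|\zeta_\tau|\leq Ce^{-\gamma_0\tau}|\zeta|$. So $\zeta$ has a limit $\zeta_*\neq0$, which is positive in case (B).

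Now regard $v$ and $\zeta$ along the orbit of $p$ as functions of $\e$. By \eqref{zeta} and continuous dependence on bounded $\tau$-intervals,
$$\limsup_{p\to p_*}|\zeta(\e)-\zeta_*|\leq C\e,\qquad0<\e\leq\e_2.$$
By \eqref{vdecay}, every sequence $p\to p_*$ has a subsequence along which $\e(p)^{-\lambda-\gamma_0}$ tends to some $\theta\in\C$ and $\e(p)^{-\gamma_0}v$ converges locally uniformly on $(0,\e_2]$. The limit $v_\infty$ solves \eqref{fuchs}, is $O(\e^{-\gamma_0})$, and satisfies $\e^{-\lambda}\Pi v_\infty\to\theta\zeta_*$ as $\e\to0$. Hence $v_\infty=2\re(\theta\zeta_*\Psi)$ in case (A), and $v_\infty=\zeta_*\Psi$ in case (B).

The number $\varphi_\nu(p)$ is a $C^1$ function of $v(\e_2)$, which vanishes at $0$ and has differential $\cL$ there. This proves \eqref{spiral} with $C_*=2\zeta_*\cL(\Psi)$, and \eqref{film} with $C_*=\zeta_*\cL(\Psi)$.
\end{proof}

\subsection{\bf Receding profiles}

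\begin{theorem}\label{receding}
For $\alpha=\nu$, there are infinitely many receding profiles with pairwise different $(\xi_0,\kappa)$. For every $J$, there are at least $J$ of them if $\alpha$ is sufficiently close to $\nu$.
\end{theorem}
\begin{proof}
We look for $H(\xi)=\delta^\nu G(\eta)$ with $\xi=1+\delta\eta$ and small $\delta>0$. Equation \eqref{profile} holds if
$$G^nG'''=K\Big(G+\delta\eta G-\delta(\alpha+1)\int_0^\eta G\Big).$$
With $G=\eta^2F$, this reads $G'''=\eta^{2-2n}N[F]$, where
$$N[F]:=KF^{-n}\Big(F+\delta\eta F-\delta(\alpha+1)\eta\int_0^1r^2F(r\eta)\,dr\Big).$$
For small $\eta_0$, the contraction principle gives a solution of
$$F(\eta)=1+\frac{\eta^{3-2n}}2\int_0^1(1-r)^2r^{2-2n}N[F](r\eta)\,dr$$
near $1$ in $C([0,\eta_0])$. It depends continuously on $\alpha$ and on $\delta\in[0,1]$. Integrating $G'''$ gives $D_\eta^j(F-1)=O(\eta^{3-2n})$ for $j\leq2$. For larger $j$, this follows by induction from $(D_\eta+2)(D_\eta+1)D_\eta F=\eta^{3-2n}N[F]$.

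At $\eta=\eta_0$, $H$ defines the point $p(\delta,\alpha)$ of the second chart with
\begin{align*}
a&=\xi^{-1/3}G^{1/\nu-1}G',&b&=\xi^{-2/3}G^{2/\nu-1}G'',\\
\tilde c&=(\alpha+1)\xi^{1/3}G^{-1-1/\nu}\textstyle\int_0^{\eta_0}G,&\e&=\delta\,\xi^{-4/3}G^{1/\nu}.
\end{align*}
This point is continuous up to $\delta=0$. If $\eta_0$ is small, then $a>\nu$ and $b>0$ at $p_*:=p(0,\nu)$. By Proposition~\ref{inner} with $c=1$ and by \eqref{chart2}, we are in case (A).

Since $\omega>0$, \eqref{spiral} shows that $\delta\mapsto\varphi_\nu(p(\delta,\nu))$ changes sign infinitely often as $\delta\to0$. Any $J$ of these sign changes persist for $\alpha$ near $\nu$. By Proposition~\ref{outer}(a), each zero $\delta>0$ gives a receding profile after the rescaling \eqref{scaling}. The quantity $\kappa\xi_0^{2-4/n}$ is invariant under \eqref{scaling} and equals $\delta^{\nu-2}$. So different zeros give different pairs $(\xi_0,\kappa)$.
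\end{proof}

\subsection{\bf Waiting profiles}

\begin{theorem}\label{waiting}
If $n<3/4$ and $\alpha>\nu$ is sufficiently close to $\nu$, there is a waiting profile.
\end{theorem}
\begin{proof}
By Propositions~\ref{inner} and \ref{outer}(b), $p_*:=L_\nu$ falls under case (B). Choose a small compact neighborhood $\cU$ of $L_\nu$ in $\{\e\geq0\}$ on which $\varphi_\nu\geq C_*\e^\nu/2$. Put $\cU_1:=\cU\cap\{\e\leq\e_1\}$. The return map $\mathsf R_\alpha:=\mathsf E_\alpha\circ\mathsf T_\alpha$ is defined and continuous where $\varphi_\alpha\geq0$. If we fix $\e_1$ small and then $\alpha>\nu$ close to $\nu$, the following holds.
\begin{itemize}
\item[(1)] $\mathsf R_\alpha$ maps $\cU_1\cap\{\varphi_\alpha\geq0\}$ into $\cU$.
\item[(2)] On $\cU_1\cap\{\e=\e_1\}$, we have $\varphi_\alpha>0$ and $\e\circ\mathsf R_\alpha>\e_1$.
\item[(3)] For some $\e_0>0$, we have $\varphi_\alpha<0$ on $\cU_1\cap\{\e\leq\e_0\}$.
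\end{itemize}
Indeed, (1) holds because $\mathsf R_\alpha(p)\to L_\nu$ as $(\e(p),\alpha)\to(0,\nu)$. For $\alpha=\nu$, (2) follows from $\e\circ\mathsf R_\nu\geq1/(C|\log\e_1|)$, and it persists by compactness. Property (3) follows from $\Phi_\alpha(Q_\alpha)<0$.

Call a path in $\cU_1$ {\em crossing} if it runs from $\{\e=0\}$ to $\{\e=\e_1\}$. By (2) and (3), $\varphi_\alpha$ has a last zero on such a path. Apply $\mathsf R_\alpha$ to the part of the path which begins at this zero. The image lies in $\cU$, starts at $L_\alpha$, and ends in $\{\e>\e_1\}$. So an initial piece of the image is again crossing.

By induction, for each $j$ there are points $p_0,\dots,p_j\in\cU_1\cap\{\varphi_\alpha\geq0\}$ with
$$\varphi_\alpha(p_0)=0,\qquad\mathsf R_\alpha(p_i)=p_{i-1}\quad(i\geq1).$$
A diagonal argument gives an infinite sequence with these properties. By (3), $\e(p_i)\geq\e_0$ for all $i$. Thus the points $p_i$ with $i\geq1$ lie in a compact set on which $\e>0$ and $\varphi_\alpha>0$. The arcs from $p_i$ to $p_{i-1}$ therefore lie in a fixed compact subset of $\{\e>0\}$, and each of them takes a time of at least $s_2$. Together they form the entire backward orbit of $p_0$.

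By \eqref{reconstruct}, $\xi\to0$ and $H\sim\xi^{4/n}$ as $s\to-\infty$. Each $D_\xi^j\log H$, $j\geq1$, is a smooth function on $\{\e>0\}$, so it is bounded along the backward orbit. The behavior as $\xi\to\infty$ is given by Proposition~\ref{outer}(a).
\end{proof}

\section{\bf Maximal regularity near a profile}

In this section, we fix an $\alpha$-droplet $h_0$ and a profile $H$. We put
$$(k,\vartheta):=\begin{cases}(2,\,4-3n)&\text{if $H$ is receding},\\(4/n,\,-3)&\text{if $H$ is waiting}.\end{cases}$$
Formulas near the boundary are written for the left end. At the right end we use their mirror images.

\subsection{\bf An approximate solution}
Let $\mathfrak m:=\int h_0$. We describe a film by the function $X(m,t)$, $0<m<\mathfrak m$, with $\int_{-\infty}^Xh\,dx=m$. Then $h=1/X_m$ and $\partial_x=h\partial_m$. A smooth solution of
\begin{equation}\label{lagr}
X_t=\cV(X):=h^{n-1}h_{xxx}
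\end{equation}
with $X_m>0$ gives a solution of the thin film equation on its positivity set.

Choose a smooth coordinate $z\in I:=(0,1)$ on $(0,\mathfrak m)$ such that $m=z^{k+1}/(k+1)$ near $0$, and symmetrically near $1$. Let $\rho>0$ be smooth on $I$ and equal to the distance to $\partial I$ near $\partial I$. Put $D:=\rho\partial_z$. Near $z=0$, with $q:=X_z$, we have $h=z^k/q$ and $\partial_x=(zq)^{-1}D$. Hence
\begin{equation}\label{structure}
\cV(X)=z^{kn-3}\Big(k(k-1)(k-2)q^{-n-3}+\sum_{j=1}^3F_j(q,Dq)D^jq\Big),
\end{equation}
where the $F_j$ are smooth for $q>0$. The first term is absent if $k=2$.

Near $z=0$, the self-similar solution $R^\alpha H(x/R)$ corresponds to
$$\bar X=R\,\Theta\big(zR^{-(\alpha+1)/(k+1)}\big),\qquad\int_{\xi_0}^{\Theta(\zeta)}H=\frac{\zeta^{k+1}}{k+1}.$$
Let $X_0$ correspond to $h_0$. By the behavior of $H$ at infinity, $\bar X(\cdot,t)\to X_0$ in $C^\infty_{loc}$ for small $z>0$ as $t\to0$. By \eqref{lagr}, $\bar X$ is smooth up to $t=0$ there.

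Equation \eqref{lagr} has a unique formal power series solution in $t$ starting at $X_0$. By Borel's lemma, this series is the Taylor series of a smooth function on $I\times[0,1]$. With fixed cut-off functions in $z$, we glue this function to $\bar X$ and to its mirror image. We obtain a function $Y$ which is self-similar near $\partial I$, and $Y_z>0$ for $0\leq t\leq T_0$ if $T_0\leq1$ is small. The error
$$f:=\cV(Y)-Y_t$$
is smooth, is supported in a fixed compact subset of $I$, and vanishes to infinite order at $t=0$.

We record some bounds for $Y$. By the definition of a profile, $\int_{\xi_0}^\xi H\sim(\xi-\xi_0)H$. The function $\Theta'=\zeta^k/H(\Theta)$ is comparable to $1$ for $\zeta\leq1$, and to a power of $\zeta$ for $\zeta\geq1$. For $j\geq1$, $D_\zeta^j\log\Theta'$ is bounded, and it is $O(\zeta^{3-2n})$ if $k=2$. Therefore, uniformly in $z$,
\begin{equation}\label{tame}
\begin{gathered}
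1/Y_z\ \text{ and }\ D^j\partial_t^iY_z\ \text{ are tame for }i,j\geq0;\\
\rho^{2n-3}D^j\partial_t^iY_z\ \text{ is tame for }k=2,\ j\geq1,\ i\geq0.
\end{gathered}
\end{equation}

In the rest of this section, $x=Y(z,t)$, $h$ is the height belonging to $Y$, and $V=h^{n-1}h_{xxx}$. Let $y=x-\xi_0R$ near the left end, extended to a smooth function comparable to the distance to the two edges. Define $W$ by $W\,dx=\rho^\vartheta dz$. Near the left end, $W$ is a constant multiple of $m^{(\vartheta-k)/(k+1)}h$. With constants {\em independent of $t$}, we have
\begin{gather}
|y^j\partial_x^jh|\leq C_jh,\qquad|y^j\partial_x^jW|\leq C_jW,\qquad h\leq Cy^2,\qquad|V|\leq C,\label{uniform}\\
h^ny^{-4}\leq C_\delta/t\quad\text{on }\{y\geq\delta R\}.\label{rate}
\end{gather}
Here $\delta>0$ is arbitrary, and $\delta=0$ is allowed for a waiting profile. Away from the ends, these bounds are clear. Near the ends, they follow by scaling from the definition of a profile. For $V$ we use $|H^{n-1}H'''|\leq C(1+\xi)^{n\alpha-3}$ and $n\alpha\geq3$. For \eqref{rate} we use $R^{4-n\alpha}\sim t$ and $n\alpha<4$.

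\subsection{\bf Weighted function spaces}
We work with the Hilbert spaces
$$E_0:=L_2(I,\rho^\vartheta dz),\qquad E_1:=\{u\in E_0:\ \rho^{kn+j-4}\partial_z^ju\in E_0,\ j=2,3,4\},$$
with norms $\|\cdot\|_0$ and $\|\cdot\|_1$. They do not depend on $t$, and $E_1$ is dense in $E_0$.

\begin{prop}\label{smooth}
For $u\in E_1$,
\begin{equation}\label{embed}
|u|+|u_z|+|Du_z|+|D^2u_z|\leq C\|u\|_1.
\end{equation}
In the waiting case, moreover, $|u|\leq C\rho\|u\|_1$. For $t>0$, the map
$$\cF(t,u):=\cV(Y(t)+u)-\cV(Y(t))\in E_0$$
is smooth on a set $\{\|u\|_1<t^C/C\}$, and each of its derivatives is tame there.
\end{prop}
\begin{proof}
If $k=2$, then $D^ju_z\in L_2(\rho^{n-2}dz)$ for $j=1,2,3$. Since $n<1$, these functions lie in $L_2(dz/\rho)$, and $u_{zz}\in L_1(I)$. If $k=4/n$, then $u/\rho$ belongs to $H^4$ in the variable $\int dz/\rho$, the first derivative being controlled by interpolation. In both cases, the pointwise bounds follow from Sobolev's embedding in this variable.

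Now apply \eqref{structure} and \eqref{tame}. For $k=2$, multiplication by $z^{2n-3}$ maps $L_2(z^{n-2}dz)$ into $E_0$. The former space contains $D^jY_z$ and $D^ju_z$ for $j=1,2,3$, and the factors $F_j(q,Dq)$ depend smoothly on $(t,u)$ in $L_\infty$. For $k=4/n$, each term of $\cF/z$ is the product of some $D^ju_z\in L_2(dz/z)$, $0\leq j\leq3$, and a smooth function of $u_z$, $Du_z$ and the $D^iY_z$.
\end{proof}

\subsection{\bf The linearized operator}
Let $A(t):=-\partial_u\cF(t,0)$. A displacement $u$ changes the height at fixed $x$ by $-(hu)_x$. Hence
\begin{equation}\label{A}
\begin{aligned}
A(t)u&=h^{n-1}(hu)_{xxxx}+(n-1)Vh^{-1}(hu)_x-V_xu\\
&=h^{n-2}(h^2u_{xx})_{xx}+4h^{n-2}Su_{xx}+(n+3)Vu_x,
\end{aligned}
\end{equation}
where $S:=hh_{xx}-h_x^2/2$. Note that $S_x=h^{2-n}V$ and that $S$ vanishes at the edge.

\begin{prop}\label{resolvent}
There is some $C_0\geq1$ such that, for $0<t\leq T_0$,
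\begin{equation}\label{accretive}
\re(A(t)u|u)_{E_0}\geq-\frac{C_0}t\|u\|_0^2,\qquad u\in E_1.
\end{equation}
If $\re\lambda\geq2C_0/t$, then $\lambda+A(t):E_1\to E_0$ is invertible. The norm of its inverse in $\cL(E_0,E_1)$ is tame, uniformly in $\lambda$, and its norm in $\cL(E_0)$ is at most $C/|\lambda|$.
\end{prop}
\begin{proof}
(i) Put
$$[u]^2:=\int Wh^n\big(|u_{xx}|^2+y^{-2}|u_x|^2+y^{-4}|u|^2\big)\,dx.$$
For test functions $u,v$, \eqref{uniform} and integration by parts give $|(Au|v)_{E_0}|\leq C[u][v]$ and
$$\re(Au|u)_{E_0}=\int Wh^n\big(|u_{xx}|^2+c_1y^{-2}|u_x|^2+c_0y^{-4}|u|^2\big)\,dx.$$
Here $c_0,c_1$ are fixed polynomials in the ratios $y^j\partial_x^jh/h$ and $y^j\partial_x^jW/W$. In particular, they are bounded uniformly in $t$.

Let $k=2$. As $y/R\to0$, these ratios tend to their values for $h=y^2$ and $W=y^{4-3n}$. For this pair, $S=V=0$, and for real $u$
\begin{align*}
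\int y^{-n}u\,(y^4u'')''\,dy=\int y^{4-n}\Big(u''^2&+2n(1-n)\frac{u'^2}{y^2}\\
&+\frac{n(n+1)(2-n)(1-n)}2\frac{u^2}{y^4}\Big)dy.
\end{align*}
All coefficients are positive. So there is some $\delta>0$, independent of $t$, such that $c_0,c_1$ have a positive lower bound on $\{y<\delta R\}$. In the waiting case, we take $\delta=0$.

We split $\{y\geq\delta R\}$ into intervals of length comparable to $y$. On each of them, the weights are comparable to constants, and we interpolate $u_x$ between $u_{xx}$ and $u$. By \eqref{rate}, this gives
\begin{equation}\label{garding}
\re(Au|u)_{E_0}\geq\frac1C[u]^2-\frac{C_0}t\|u\|_0^2.
\end{equation}

(ii) Let $Z:=\{u\in E_0\cap H^2_{loc}:[u]<\infty\}$. Cutting off dyadically at the edges shows that test functions are dense in $Z$. Moreover, $E_1\subset Z$; for $k=2$, this uses \eqref{embed} and $n<1$. This proves \eqref{accretive}. Let $\re\lambda\geq2C_0/t$ and $F\in E_0$. By \eqref{garding} and the Lax--Milgram theorem, $(\lambda+A)u=F$ has a unique weak solution in $Z$, and
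$$|\lambda|\|u\|_0^2+[u]^2\leq C\|F\|_0\|u\|_0.$$
It remains to show that
\begin{equation}\label{elliptic}
\|u\|_1\leq Ct^{-C}\big(\|Au\|_0+[u]+\|u\|_0\big).
\end{equation}

(iii) In this step, all constants are tame. On compact subsets of $I$, \eqref{elliptic} is the interior estimate for an ordinary differential operator. In the waiting case, near $z=0$ we have $A=\sum_{j\leq4}a_jz^j\partial_z^j$, where $a_j$ and $1/a_4$ are tame. So \eqref{elliptic} follows by summing the rescaled interior estimates over dyadic intervals.

Let $k=2$. Near the left end, we have $y\sim z$, $h\sim y^2$, $W\sim y^{4-3n}$ and $|h^{n-2}S|\leq Cy$. Since $n<1$, the last two terms of \eqref{A} are bounded in $E_0$ by $C[u]$. Thus $w:=h^2u_{xx}$ satisfies
$$\int y^{n-4}|w_{xx}|^2+y^{-n-4}|w|^2\,dx\leq C\big(\|Au\|_0+[u]\big)^2$$
there. The first term shows that $w$ is $C^1$ up to the edge. The second then forces $w=w_x=0$ at the edge. By Hardy's inequality, $\int y^{n-6}|w_x|^2+y^{n-8}|w|^2\,dx$ obeys the same bound. Hence so does $\int y^{n+2j-4}|\partial_x^ju|^2dx$ for $j=2,3,4$. In particular, $u_x$ is bounded. Passing from $x$ to $z$ by the chain rule and \eqref{tame}, we obtain \eqref{elliptic}.
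\end{proof}

For $0<T\leq T_0$, let $\bH_N(E)$ be the space of all $u\in H^2((0,T),E)$ with
$$\|u\|_{\bH_N(E)}:=\sum_{i=0}^2\|t^{-N}\partial_t^iu\|_{L_2((0,T),E)}<\infty.$$

\begin{theorem}\label{MR}
There is some $l\geq0$ such that, for all large $N$, $\partial_t+A(t)$ has a bounded right inverse from $\bH_{N+l}(E_0)$ to $\bH_N(E_1)$. Its norm is bounded independently of $T$.
\end{theorem}
\begin{proof}
By density, it suffices to consider smooth right-hand sides $F$ vanishing near $t=0$. We use the following standard result. If $A\in C([t_1,T],\cL(E_1,E_0))$ and each $-A(t)$ generates an analytic semigroup on the Hilbert space $E_0$ with domain $E_1$, then the Cauchy problem has maximal $L_2$-regularity \cite{deS,PS}. By Proposition~\ref{resolvent}, we obtain a solution $u\in H^1(E_0)\cap L_2(E_1)$ of $u'+Au=F$ vanishing near $0$. For $N\geq C_0$, \eqref{accretive} gives
\begin{equation}\label{basic}
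\|u(t)\|_0\leq\int_0^t(t/s)^{C_0}\|F(s)\|_0\,ds\leq t^N\|s^{-N}F\|_{L_2(E_0)}.
\end{equation}

Cover $(0,T]$, with bounded overlap, by intervals with centers $t_0$ and lengths comparable to $t_0^{l_1}/C_1$. Take a subordinate partition of unity with tame first derivatives. For a member $\chi$ of this partition,
$$(\chi u)'+\Big(A(t_0)+\frac{2C_0}{t_0}\Big)\chi u=\chi F+\Big(\chi'+\frac{2C_0}{t_0}\chi\Big)u+(A(t_0)-A(t))\chi u.$$
Extend the right-hand side by zero for $t>T$. By Plancherel's theorem and Proposition~\ref{resolvent}, its $L_2(E_0)$-norm controls $\|\chi u\|_{L_2(E_1)}$ with a tame constant. Since $A'$ is tame, the last term can be absorbed if $l_1$ and $C_1$ are large. Summing over the partition and using \eqref{basic}, we obtain
$$\|t^{-N+l_0}u\|_{L_2(E_1)}\leq C_N\|t^{-N}F\|_{L_2(E_0)},$$
where $l_0$ does not depend on $N$. By taking difference quotients, we see that $u'$ and $u''$ solve the same equation with the right-hand sides $F'-A'u$ and $F''-2A'u'-A''u$. Two more applications of the estimate complete the proof.
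\end{proof}

\section{\bf Application to the thin film equation}

\begin{theorem}\label{gluing}
Let $h_0$ be an $\alpha$-droplet and $H$ a receding or waiting profile. Then \eqref{TFE} has a regular solution on some interval $[0,T]$ with the following properties. If $H$ is receding, then as $t\to0$,
\begin{gather*}
x_-(t)=(\xi_0+o(1))R(t),\qquad1-x_+(t)=(\xi_0+o(1))R(t),\\
\lim_{x\downarrow x_-(t)}\frac{h(x,t)}{(x-x_-(t))^2}=(\kappa+o(1))R(t)^{\alpha-2}.
\end{gather*}
If $H$ is waiting, then $x_-\equiv0$, $x_+\equiv1$, and $h(\cdot,t)\sim\sd^{4/n}$ in $\Omega$ for each $t>0$.
\end{theorem}
\begin{proof}
(i) The function $X=Y+u$ solves \eqref{lagr} iff
$$u'+A(t)u=f+\mathcal N(t,u),\qquad\mathcal N(t,u):=\cF(t,u)+A(t)u.$$
On the unit ball of $\bH_N(E_1)$, we have
\begin{equation}\label{small}
\|u(t)\|_1+\|u'(t)\|_1\leq2t^N.
\end{equation}
The map $\mathcal N$ and its partial derivatives in $t$ vanish to second order at $u=0$. By Proposition~\ref{smooth} and the chain rule, for $u,v$ in this ball,
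$$\|\mathcal N(\cdot,u)-\mathcal N(\cdot,v)\|_{\bH_{N+l}(E_0)}\leq CT^{N-l-C}\|u-v\|_{\bH_N(E_1)}.$$
Here $N$ is large, $T$ is small, and $C$ is independent of both. We fix $N$ large. The norm of $f$ in $\bH_{N+l}(E_0)$ tends to zero with $T$. So, for small $T$, Theorem~\ref{MR} and the contraction principle give a solution $u\in C^1([0,T],E_1)$ satisfying \eqref{small}.

(ii) By \eqref{tame}, \eqref{embed} and \eqref{small},
\begin{equation}\label{close}
|D^j(X_z/Y_z-1)|\leq Ct^{N-C},\qquad j=0,1,2.
\end{equation}
In particular, $X_z>0$. In the interior, \eqref{lagr} is a quasilinear parabolic equation with H\"older continuous coefficients, so $X$ is smooth for $t>0$ by Schauder theory. Now let $h$ be the height belonging to $X$. Its left edge is $x_-(t)=\xi_0R(t)+u(0,t)$. This is a $C^1$ function, because $1/(4-n\alpha)\geq1$. Hence (R1) holds.

The height belonging to $Y$ satisfies (R2) by \eqref{uniform}. Since $N$ is large, \eqref{close} transfers these bounds to $h$. The velocity $V=Y_t+u_t$ is bounded by \eqref{uniform} and \eqref{small}. The functions $X_{zt}$ and $V_x=X_{zt}/X_z$ are tame, which gives the rest of (R3). Furthermore, $X(\cdot,t)\to X_0$ in $C^1_{loc}(I)$ as $t\to0$. Together with (R2), this shows that $h$ is continuous and that $h(0)=h_0$.

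(iii) In the receding case, the limit in the statement equals $X_z(0,t)^{-3}$, while $Y_z(0,t)^{-3}=\kappa R^{\alpha-2}$. So the asymptotics follow from \eqref{small} and \eqref{close}. In the waiting case, $u$ vanishes on $\partial I$. For fixed $t>0$, we have $X_z\sim1$, and hence $h\sim\rho^{4/n}\sim\sd^{4/n}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
Apply Theorem~\ref{gluing} to the profiles of Theorem~\ref{receding}. The pair $(\xi_0,\kappa)$ can be recovered from the solution on any interval $[0,T]$, so these solutions are distinct. Their supports shrink because $\xi_0>0$. This proves (a) and (b). Part (c) follows from Theorems~\ref{waiting} and \ref{gluing}.
\end{proof}

\begin{cor}\label{global}
Let $1/2<n<n_*$, and let $h_0$ be a $3/n$-droplet. On any bounded open interval containing $\bar\Omega$, problem \eqref{TFE} with the Neumann and no-flux boundary conditions of \cite{BBD} has infinitely many global non-negative weak solutions which are $C^1$ in space for almost every $t>0$.
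\end{cor}
\begin{proof}
For $0<n<3$, every non-negative $H^1$ datum has a global weak solution with this regularity \cite{BBD}. Let $h$ be one of the solutions of Theorem~\ref{main}(a), defined on $[0,T]$ and supported in $\bar\Omega$. It is a weak solution by Proposition~\ref{identities}. We continue it beyond $T$ by the global solution with datum $h(\cdot,T)$. The resulting weak solutions are distinct, since they already differ near $t=0$.
\end{proof}

\begin{remark}
Adding periodic variables on which $h$ does not depend, we obtain non-uniqueness for $\partial_th+\operatorname{div}(h^n\nabla\Delta h)=0$ on $\R\times\mathbb T^{d-1}$ in every dimension $d$.
\end{remark}

\begin{remark}
Both ends of the range of $n$ are visible at the equilibrium $\tilde P$. At $n=n_*$, the roots of \eqref{sigma} become real. At $n=1/2$, the real eigenvalue $-\nu-1$ overtakes them. We do not know whether uniqueness holds outside this range. Nor do we determine which of our solutions are limits of a given regularization of \eqref{TFE}.
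\end{remark}

\end{document}
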